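\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\scrP}{\mathscr{P}}
\newcommand{\bfN}{\mathbf{N}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\ov}{\overline}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Cubulating a hyperbolic group from one Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

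\begin{document}

\begin{abstract}
Let $G$ be a hyperbolic group and $\scrP$ an almost malnormal collection of quasiconvex, virtually special subgroups. We show that $G$ is virtually special as soon as a single sufficiently long Dehn filling of $(G,\scrP)$ is hyperbolic and virtually special. This is a converse to Wise's malnormal special quotient theorem. As an application, we cubulate every hyperbolic ascending HNN extension of a torsion-free hyperbolic group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Take a hyperbolic group $G$ and an almost malnormal collection $\scrP$ of quasiconvex subgroups. Wise's malnormal special quotient theorem \cite{Wise} says that if $G$ is virtually special, then so are many Dehn fillings of $(G,\scrP)$. In practice, it is often the filling that is easier to understand, because the subgroups that obstruct a construction of walls can be made finite in it. One would therefore like to know whether virtual specialness passes back from the filling to $G$.

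The only earlier result in this direction that we know is the filling criterion in OpenAI's recent proof that hyperbolic one-relator groups are virtually special \cite{OpenAI}. It applies when $G$ is torsion-free, locally indicable, coherent, $L^2$-acyclic and of cohomological dimension at most two, when the members of $\scrP$ are virtually special, and when there are arbitrarily long virtually special fillings. Its proof produces a virtual fibration with free fibre, so it cannot reach beyond virtually free-by-cyclic groups.

In this article, we prove the converse of Wise's theorem for all hyperbolic groups. No homological hypothesis is needed, and one filling suffices.

\subsection{Main result}

We call a group \emph{cubulable} if it is hyperbolic and acts properly and cocompactly on a CAT(0) cube complex. By Agol's theorem \cite{Agol}, this is the same as being hyperbolic and virtually compact special.

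Let $G$ be hyperbolic relative to $\scrP=\{P_1,\dots,P_k\}$, where $G$ and the $P_i$ are finitely generated. Given a tuple $\bfN=(N_1,\dots,N_k)$ of normal subgroups $N_i\lhd P_i$, the associated \emph{filling} is
\[G(\bfN)=G/\ncl{N_1\cup\dots\cup N_k}.\]
The filling is \emph{peripherally finite} if every $P_i/N_i$ is finite. It \emph{avoids} a set $\Phi\subset G\setminus\{1\}$ if every $N_i$ is disjoint from $\Phi$. A statement holds for \emph{sufficiently long} fillings if it holds for all fillings that avoid some fixed finite set. Recall that a hyperbolic group is hyperbolic relative to any finite almost malnormal collection of quasiconvex subgroups \cite{Bowditch}.

\begin{theorem}\label{thm:main}
Let $G$ be a hyperbolic group and $\scrP$ a finite almost malnormal collection of quasiconvex subgroups. There is a finite set $\Phi\subset G\setminus\{1\}$ for which the following are equivalent.
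\begin{enumerate}
\item The group $G$ is cubulable.
\item Every $P\in\scrP$ is cubulable, and every finite subset of $G\setminus\{1\}$ is avoided by a cubulable, peripherally finite filling.
\item Every $P\in\scrP$ is cubulable, and some filling that avoids $\Phi$ is cubulable.
\end{enumerate}
\end{theorem}

The implication from (1) to (2) is Wise's theorem, and what we prove is that (3) implies (1). Neither condition in (3) can be dropped. Indeed, short fillings may be trivial, and the free product of $\bbZ$ with a residually finite Kazhdan hyperbolic group has arbitrarily long virtually free fillings.

Theorem~\ref{thm:main} is a case of a monotonicity statement, in which the peripheral subgroups are arbitrary. We write $\bfN'\leq\bfN$ if $N_i'\leq N_i$ for all $i$.

\begin{theorem}\label{thm:monotone}
Let $(G,\scrP)$ be relatively hyperbolic. There is a finite set $\Phi\subset G\setminus\{1\}$ with the following property. Suppose that $G(\bfN)$ is a cubulable filling that avoids $\Phi$. If $\bfN'\leq\bfN$ and every $P_i/N_i'$ is cubulable (for instance, finite), then $G(\bfN')$ is cubulable.
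\end{theorem}

One good filling thus produces an infinite supply of them, which gives:

\begin{cor}\label{cor:rf}
Let $(G,\scrP)$ and $\Phi$ be as in Theorem~\ref{thm:monotone}. If the members of $\scrP$ are residually finite and some filling that avoids $\Phi$ is cubulable, then $G$ is residually finite.
\end{cor}

For cyclic peripheral subgroups, we find that killing a high power of an element never creates a cubulation.

\begin{cor}\label{cor:powers}
Let $G$ be a torsion-free hyperbolic group and $1\neq g\in G$. There is $n_0$ such that $G$ is cubulable if and only if $G/\ncl{g^n}$ is cubulable for some $n\geq n_0$.
\end{cor}

The combination theorems of Hsu--Wise \cite{HsuWise} and Wise \cite{Wise} require quasiconvex edge groups. In the next statement, the edge group may be arbitrarily distorted on one side.

\begin{cor}\label{cor:amalgam}
Let $\Gamma=U*_CV$, with $U$ and $V$ cubulable and $C$ almost malnormal and quasiconvex in $U$. Assume that every finite index subgroup of $C$ contains the intersection of $C$ with a finite index subgroup of $V$. Then $\Gamma$ is cubulable.
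\end{cor}

The last assumption holds whenever $V$ is subgroup separable. For example, $V$ may be a closed hyperbolic $3$-manifold group \cite{Agol} and $C$ any finitely generated subgroup of it.

Our main application concerns mapping tori. Hagen and Wise cubulated hyperbolic mapping tori of automorphisms of free groups \cite{HW15,HW16}, and Dahmani, Krishna and Mutanguha treated automorphisms of all hyperbolic groups \cite{DKM}. Injective endomorphisms of free groups were treated in \cite{OpenAI}. We complete this picture in the torsion-free case.

\begin{theorem}\label{thm:ascending}
Let $H$ be a torsion-free hyperbolic group and $\alpha$ an injective endomorphism of $H$. If the ascending HNN extension $\langle H,t\mid tht^{-1}=\alpha(h)\rangle$ is hyperbolic, then it is cubulable.
\end{theorem}

When $H$ is not free, these groups have cohomological dimension three, so the criterion of \cite{OpenAI} does not apply to them. Our proof uses the free case from that preprint. The other results above do not depend on it.

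\subsection{Method}

The main idea comes from Dahmani and Krishna's cubulation of free-product-by-cyclic groups \cite{DK}. Their walls are not full, so they \emph{saturate} them: each peripheral flow line that a wall touches is added to the wall. The resulting stabilisers are full and relatively quasiconvex. As in \cite{DKM}, an improper action on a cube complex is then upgraded by a theorem of Groves and Manning \cite{GM23}.

We saturate with horoballs in place of flow lines, and we do so in the filled group. The difficulty to overcome is one of quantifiers. The walls of a filling are only given after the filling has been chosen, and they may be very badly quasiconvex compared with its length. However, the hull of any set in a hyperbolic graph is \emph{uniformly} quasiconvex, and it remains so after adding all the horoballs that it meets. Away from the depths of the horoballs, the cusped space of $G$ maps to that of the filling by a local isometry at a large scale. In the depths, a saturated set is either everything or nothing. The preimage of a saturated hull is therefore locally quasiconvex, with constants that do not depend on the wall, and its components are globally quasiconvex. Local-to-global arguments of this kind are familiar from geometric small cancellation theory \cite{DelzantGromov,Coulon}.

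We set up the cusped space in Section~\ref{sec:cusped} and recall the facts about cubulations that we need in Section~\ref{sec:cubulation}. In Section~\ref{sec:walls}, we saturate the walls of the filling and lift them. The vertex stabilisers of the resulting cube complex virtually lie in the filling kernel, which is a free product. This leads to the proofs of Theorems~\ref{thm:main} and~\ref{thm:monotone} and their corollaries in Section~\ref{sec:proof}. Theorem~\ref{thm:ascending} is proved in Section~\ref{sec:ascending}.

\subsection{Questions}

Two natural strengthenings are left open by our argument.

\begin{question}
Under the hypotheses of Corollary~\ref{cor:rf}, does $G$ act relatively geometrically on a CAT(0) cube complex, in the sense of \cite{EG}?
\end{question}

The walls of Section~\ref{sec:walls} are available for any peripheral subgroups, but they need not cut free products of finitely many conjugates of the $N_i$.

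\begin{question}
Does Corollary~\ref{cor:amalgam} hold without the assumption on finite index subgroups of $C$?
\end{question}

\section{The cusped space}\label{sec:cusped}

\subsection{Horoballs}

Fix a relatively hyperbolic pair $(G,\scrP)$ and a finite generating set of $G$ that contains a generating set of each $P_i$. The \emph{cusped space} $X$ of \cite{GM08} is the following locally finite graph. Start from the Cayley graph of $G$, and add a vertex $(g,i,n)$ for each $g\in G$, $1\leq i\leq k$ and $n\geq1$. Set $(g,i,0)=g$. Join $(g,i,n)$ to $(g,i,n+1)$ by a \emph{vertical} edge. For $n\geq 1$, join $(g,i,n)$ to $(gp,i,n)$ by a \emph{horizontal} edge whenever $p\in P_i$ has word length between $1$ and $2^n$ in $P_i$.

The integer $n$ is the \emph{depth} of $(g,i,n)$. The \emph{horoball} over $gP_i$ consists of the vertices $(gp,i,n)$ with $p\in P_i$ and $n\geq0$. Horoballs are connected, and a vertex of positive depth lies in exactly one of them. Subsets of graphs will always be sets of vertices, and $\delta$-hyperbolic means that geodesic triangles are $\delta$-slim.

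\begin{lemma}\label{lem:horoball}
If a cusped space is $\delta$-hyperbolic, then its horoballs are $2\delta$-quasiconvex.
\end{lemma}

\begin{proof}
Vertical paths are geodesics, since depth is $1$-Lipschitz. Two vertices of a horoball can be moved down vertically until they are equal or adjacent. A geodesic between them is thus a side of a geodesic quadrilateral whose other sides lie in the horoball.
\end{proof}

\subsection{Long fillings}

Each filling has its own cusped space, defined using the images of the $P_i$ and of the generators. Up to loops and multiple edges, it is the quotient of $X$ by the kernel of the filling.

\begin{theorem}\label{thm:filling}
There is an integer $\delta\geq1$ such that, for each finite set $E\subset G$, all sufficiently long fillings $G(\bfN)$ have the following properties.
\begin{enumerate}
\item The groups $P_i/N_i$ embed in $G(\bfN)$, which is hyperbolic relative to them, and $E$ injects into $G(\bfN)$.
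\item The cusped space of $G(\bfN)$ is $\delta$-hyperbolic.
\item The kernel $N$ of $G\to G(\bfN)$ is the free product of the groups $tN_it^{-1}$, where $1\leq i\leq k$ and $t$ runs over a suitable left transversal of $P_iN$ in $G$.
\end{enumerate}
\end{theorem}

Item (1) is \cite[Theorem 1.1]{Osin07}; see also \cite{GM08}. Item (2) is \cite[Proposition 2.3]{AGM09}; see also the appendix of \cite{Agol}. Item (3) is the Cohen--Lyndon property \cite[Theorem 5.1]{Sun}. The trivial filling $G$ is allowed. If the $P_i/N_i$ are hyperbolic, then (1) implies that $G(\bfN)$ is hyperbolic \cite[Corollary 2.41]{Osin06}.

We will compare two fillings $\bfN'\leq\bfN$. Note that $\bfN'$ avoids every set that $\bfN$ avoids. We write
\[G'=G(\bfN'),\qquad \ov G=G(\bfN),\qquad K=\ker(\pi:G'\to\ov G).\]
The cusped spaces are $X'$ and $\ov X=X'/K$, and the map between them is also denoted by $\pi$. It preserves depth, and the preimage of a horoball is a union of horoballs.

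\begin{lemma}\label{lem:localisometry}
Let $R\geq0$. If $\bfN$ is sufficiently long, then for every $\bfN'\leq\bfN$ and every vertex $x\in X'$ of depth at most $R$, the map $\pi$ sends the ball $B(x,R)$ isometrically onto $B(\pi(x),R)$.
\end{lemma}

\begin{proof}
Let $E$ be the finite set of elements of $G$ at distance at most $6R$ from $1$ in $X$, and assume that $E$ injects into $\ov G$. Suppose that $1\neq u\in K$ and $d(x,ux)\leq4R$. Lifting a geodesic to $X$, we find a vertex $\tilde x$ of depth at most $R$ and a nontrivial element $\tilde u$ of $\ker(G\to\ov G)$ with $d(\tilde x,\tilde u\tilde x)\leq4R$. If $g\in G$ is within $R$ of $\tilde x$, then $g^{-1}\tilde ug\in E$, a contradiction.

Hence, for $y,z\in B(x,R)$ and $1\neq u\in K$, we have $d(y,uz)>2R\geq d(y,z)$. So $\pi$ is isometric on the ball. It is onto because paths lift.
\end{proof}

\begin{lemma}\label{lem:kernel}
If $\bfN$ is sufficiently long and $\bfN'\leq\bfN$, then $K$ is a free product of conjugates of the groups $N_i/N_i'$.
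\end{lemma}

\begin{proof}
Use the notation of Theorem~\ref{thm:filling}(3). For each $i$, any $g\in G$ can be written as $utp$ with $u\in N$, $t$ in the transversal and $p\in P_i$. Then $gN_i'g^{-1}=u(tN_i't^{-1})u^{-1}$. So the kernel of $G\to G'$ is the normal closure \emph{in $N$} of the groups $tN_i't^{-1}$, and $K$ is the free product of the groups $tN_it^{-1}/tN_i't^{-1}$.
\end{proof}

\subsection{Local quasiconvexity}

A \emph{$\sigma$-chain} is a finite sequence of vertices in which consecutive terms are at distance at most $\sigma$. The \emph{$\sigma$-components} of a set are the maximal subsets in which any two points are joined by a $\sigma$-chain.

\begin{lemma}\label{lem:localglobal}
Given $\delta,\kappa$ and $\sigma\geq2\kappa+1$, there is $R_0$ with the following property. Let $Y$ be a subset of a $\delta$-hyperbolic graph with a single $\sigma$-component. Assume that any two points of $Y$ at distance at most $R_0$ are joined by a geodesic in the $\kappa$-neighbourhood of $Y$. Then $Y$ is quasiconvex.
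\end{lemma}

\begin{proof}
Join two points of $Y$ by a $\sigma$-chain $y_0,\dots,y_n$ in $Y$ with $n$ minimal. If $\sigma|i-j|\leq R_0$, then $d(y_i,y_j)\leq R_0$. Choosing a point of $Y$ within $\kappa$ of each interior vertex of a suitable geodesic, we obtain a $\sigma$-chain in $Y$ from $y_i$ to $y_j$ with $d(y_i,y_j)$ steps. By minimality,
\[|i-j|\leq d(y_i,y_j)\leq\sigma|i-j|.\]
The chain is therefore a local quasigeodesic at scale $R_0/\sigma$, with constants that depend only on $\sigma$. If $R_0$ is large in terms of $\delta$ and $\sigma$, it is a uniform global quasigeodesic \cite[Chapter 3]{CDP}, and the Morse lemma concludes.
\end{proof}

We can now fix the constants for Sections~\ref{sec:walls} and~\ref{sec:proof}. Let $\delta$ be given by Theorem~\ref{thm:filling}, put
\[\kappa=6\delta,\qquad\sigma=16\delta,\]
and let $R_0$ be given by Lemma~\ref{lem:localglobal}. Choose a finite set $\Phi\subset G\setminus\{1\}$ such that all fillings avoiding $\Phi$ satisfy Theorem~\ref{thm:filling}, Lemma~\ref{lem:kernel}, and Lemma~\ref{lem:localisometry} with $R=R_0+\kappa$. This set depends only on $(G,\scrP)$ and the generators.

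\section{Walls and cubulation}\label{sec:cubulation}

Let $\Gamma$ be a finitely generated group with a fixed Cayley graph. The \emph{coboundary} $\partial w$ of a partition $w$ of $\Gamma$ into two nonempty sets is the set of edges that join the two sets.

\begin{defn}
Such a partition is a \emph{wall} if its stabiliser acts on $\partial w$ with finitely many orbits. A \emph{wall system} $\calW$ is a union of finitely many $\Gamma$-orbits of walls. We denote by $d_\calW(g,h)$ the number of walls of $\calW$ that separate $g$ from $h$. If $\Gamma$ is hyperbolic, we say that $\calW$ is \emph{quasiconvex} if the stabilisers of its walls are.
\end{defn}

Any subgroup that preserves $w$ and has finitely many orbits in $\partial w$ is of finite index in the stabiliser of $w$. Also, in a wall system, the number of walls whose coboundary contains a given edge is uniformly bounded.

\begin{prop}\label{prop:sageev}
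Let $\Gamma$ be hyperbolic.
\begin{enumerate}
\item Suppose that $\Gamma$ acts cocompactly on a CAT(0) cube complex with quasiconvex hyperplane stabilisers. Then there is a quasiconvex wall system $\calW$ such that a subgroup of $\Gamma$ has bounded orbits in the complex if and only if it is $d_\calW$-bounded.
\item Conversely, every quasiconvex wall system is related in this way to such an action.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), fix a vertex $o$. Each hyperplane partitions the orbit of $o$, and hence $\Gamma$. Let $\calW$ consist of those partitions in which both sets are nonempty. For each generator $s$, only finitely many hyperplanes separate $o$ from $so$, say at most $M$. It follows that the stabiliser of a hyperplane has finitely many orbits in the corresponding coboundary, and that each wall comes from at most $M$ hyperplanes. So $\calW$ is a quasiconvex wall system, and $d_\calW(g,h)\leq d(go,ho)\leq Md_\calW(g,h)$ in the combinatorial metric.

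For (2), discard the walls that have a side in a bounded neighbourhood of their stabiliser. An element of $\Gamma$ lies in boundedly many such sides, so $d_\calW$ changes by a bounded amount. Now take Sageev's dual cube complex \cite{Sageev95}. Its hyperplanes correspond to the remaining walls, and the action is cocompact by \cite{Sageev97}; see also \cite{HruskaWise}.
\end{proof}

The next theorem allows us to work with improper actions.

\begin{theorem}[{\cite[Theorems A and D]{GM23}}]\label{thm:GM}
Let a hyperbolic group $\Gamma$ act cocompactly on a CAT(0) cube complex. The hyperplane stabilisers are quasiconvex if and only if the cell stabilisers are. If the cell stabilisers are quasiconvex and cubulable, then $\Gamma$ is cubulable.
\end{theorem}

Cubulability passes to quasiconvex subgroups \cite{Haglund}, to finite index overgroups \cite[Lemma 7.14]{Wise}, and to amalgams over finite groups (for instance by Theorem~\ref{thm:GM}). Cubulable groups are residually finite \cite{Agol,HaglundWise}. Finally, we record the form of Wise's theorem that we use.

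\begin{theorem}[{\cite{Wise}, \cite[Theorem 2.7]{AGM16}}]\label{thm:MSQT}
Let $\Gamma$ be cubulable and let $\{P_1,\dots,P_k\}$ be an almost malnormal collection of quasiconvex subgroups. There are finite index subgroups $\dot P_i\lhd P_i$ such that every peripherally finite filling with $N_i\leq\dot P_i$ for all $i$ is cubulable.
\end{theorem}

\section{Walls in the cusped space}\label{sec:walls}

Throughout this section, $\bfN$ is a peripherally finite filling that avoids $\Phi$, and $\bfN'\leq\bfN$. Thus $\ov G$ is hyperbolic, and both $X'$ and $\ov X$ are $\delta$-hyperbolic. We make no assumption on the groups $P_i/N_i'$.

\subsection{Saturations}

Let $L\leq\ov G$ be a quasiconvex subgroup, and let $D\subset\ov G$ be a nonempty union of finitely many orbits of $L$. The \emph{hull} of $D$ is the union of all geodesics of $\ov X$ with both endpoints in $D$.

\begin{defn}
The \emph{saturation} $\ov Z$ of $D$ is the union of the hull of $D$ with all the horoballs that meet this hull.
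\end{defn}

The point of the next lemma is that its first item does not depend on $L$ or $D$.

\begin{lemma}\label{lem:saturation}
The saturation is $L$-invariant and satisfies the following.
\begin{enumerate}
\item It is $\kappa$-quasiconvex in $\ov X$.
\item If it contains a vertex of positive depth, then it contains the horoball of that vertex.
\item The set $\ov Z\cap\ov G$ consists of finitely many $L$-orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
Invariance and (2) are immediate from the definition.

By Lemma~\ref{lem:horoball}, each point of $\ov Z$ is joined to the hull by a geodesic in the $2\delta$-neighbourhood of $\ov Z$. Each point of the hull is joined to $D$ by a geodesic in the hull, and so are any two points of $D$. A geodesic between two points of $\ov Z$ is thus a side of a geodesic hexagon whose other five sides lie within $2\delta$ of $\ov Z$. It lies within $4\delta$ of these sides, which proves (1).

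Since the peripheral subgroups of $\ov G$ are finite, the map $(g,i,n)\mapsto g$ is a Lipschitz retraction from $\ov X$ to $\ov G$ with its word metric. So $D$ is quasiconvex in $\ov X$, and its hull lies within a bounded distance of $L$. By local finiteness, the hull consists of finitely many $L$-orbits. Each vertex lies in at most $k$ horoballs, and each horoball has finitely many vertices of depth zero. This proves (3).
\end{proof}

\subsection{Lifts of saturations are quasiconvex}

Put $Z=\pi^{-1}(\ov Z)\subset X'$ and $L'=\pi^{-1}(L)\leq G'$. We call the $\sigma$-components of $Z$ its \emph{sheets}. They are permuted by $L'$, and we denote by $H_Y$ the stabiliser in $L'$ of a sheet $Y$. By Lemma~\ref{lem:saturation}(2), a sheet that contains a vertex of positive depth contains the entire horoball of that vertex. In particular, every sheet meets $G'$.

\begin{prop}\label{prop:sheets}
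Every sheet is quasiconvex in $X'$.
\end{prop}

\begin{proof}
We check the hypothesis of Lemma~\ref{lem:localglobal}. Let $y,y'$ be points of a sheet $Y$ with $d(y,y')\leq R_0$, and let $c$ be a geodesic between them.

If the depth of $y$ exceeds $R_0$, then $c$ lies in the horoball of $y$, and hence in $Y$.

Otherwise, $\pi$ maps $B(y,R_0+\kappa)$ isometrically onto $B(\pi(y),R_0+\kappa)$. In particular, $\pi(c)$ is a geodesic with endpoints in $\ov Z$. By Lemma~\ref{lem:saturation}(1), each of its vertices is within $\kappa$ of a point of $\ov Z$, and these points lie in $B(\pi(y),R_0+\kappa)$. Lifting them, we find a point of $Z$ within $\kappa$ of each vertex of $c$, where we take $y$ itself for the first vertex. Consecutive points are at distance at most $2\kappa+1\leq\sigma$, so all of them belong to $Y$.
\end{proof}

Recall that a subgroup of $G'$ is \emph{relatively quasiconvex} if the vertices of depth zero on geodesics of $X'$ between its elements stay within a bounded distance of it \cite{Hruska}. It is \emph{full} if its intersection with each conjugate $P$ of a peripheral subgroup is finite or of finite index in $P$.

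\begin{prop}\label{prop:stabilisers}
There are finitely many $L'$-orbits of sheets. For each sheet $Y$, the group $H_Y$ acts on $Y\cap G'$ with finitely many orbits, and it is a full relatively quasiconvex subgroup of $G'$. If $G'$ is hyperbolic, then $H_Y$ is quasiconvex.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:saturation}(3), the group $L'$ has finitely many orbits in $Z\cap G'$. Every sheet meets this set, and an element of $L'$ that sends a point of $Y$ into $Y$ belongs to $H_Y$. This gives the two finiteness statements.

Consequently $H_Y$ is at finite Hausdorff distance from $Y\cap G'$. By Proposition~\ref{prop:sheets}, geodesics between elements of $H_Y$ stay within some fixed distance $r$ of $Y$. A vertex of depth zero within $r$ of $Y$ is within $2r$ of $Y\cap G'$. So $H_Y$ is relatively quasiconvex.

Let $P$ be a conjugate of a peripheral subgroup with $H_Y\cap P$ infinite. The orbit of a point of $Y$ under $H_Y\cap P$ accumulates at the parabolic fixed point of $P$. Since $Y$ is quasiconvex, a vertical ray in the horoball of $P$ stays within a bounded distance of $Y$. Thus $Y$ contains a vertex of positive depth in this horoball, and hence the whole horoball. The subgroup $K\cap P$ lies in $L'$ and preserves the horoball, so it lies in $H_Y$. It has finite index in $P$, because $\bfN$ is peripherally finite. Therefore $H_Y$ is full.

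A relatively quasiconvex subgroup whose infinite peripheral intersections are undistorted is itself undistorted \cite[Theorem 1.4]{Hruska}. This gives the last assertion.
\end{proof}

\subsection{Lifting walls}

The preimage in $G'$ of a wall of $\ov G$ is stabilised by a group that contains $K$, and this group is typically not finitely generated. We break the preimage into pieces, one for each sheet, much as a pattern in a $2$-complex is broken into tracks.

\begin{prop}\label{prop:liftwalls}
Let $\ov\calW$ be a quasiconvex wall system for $\ov G$. There are a wall system $\calW$ for $G'$ and a constant $M$ such that
\[d_{\ov\calW}(\pi(g),\pi(h))\leq M\,d_\calW(g,h)\qquad\text{for all }g,h\in G'.\]
The walls of $\calW$ have full relatively quasiconvex stabilisers. If $G'$ is hyperbolic, then $\calW$ is quasiconvex.
\end{prop}

\begin{proof}
Fix a wall $\ov w\in\ov\calW$. Let $L$ be its stabiliser and $D$ the set of endpoints of the edges of $\partial\ov w$. Form the set $Z$ and its sheets as above.

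Let $f:G'\to\bbZ/2$ be the indicator function of the preimage of one side of $\ov w$, and extend it to $X'$ by $f(g,i,n)=f(g)$. Let $df$ be its coboundary, a $\bbZ/2$-valued function on the edges of $X'$. It is $L'$-invariant.

We claim that every edge on which $df\neq0$ has both endpoints in $Z$. For an edge of the Cayley graph, this holds because its endpoints map into $D$. On vertical edges, $df$ vanishes. If $df\neq0$ on a horizontal edge, then $f$ is not constant on the peripheral coset below that edge. This coset spans a connected subgraph of the Cayley graph, so its image meets $D$, and the whole horoball lies in $Z$. The claim follows.

For a sheet $Y$, let $c_Y$ agree with $df$ on the edges with endpoints in $Y$ and vanish on all other edges. Then $df=\sum_Yc_Y$, and the summands have disjoint supports. A loop of length at most $\sigma$ meets at most one sheet, so on such a loop $c_Y$ either vanishes or agrees with $df$. In both cases its sum over the loop is zero. Since $X'$ is $\delta$-hyperbolic and $\sigma=16\delta$, these loops generate the first homology of $X'$ \cite[III.H.2]{BH}. Hence $c_Y=df_Y$ for a function $f_Y$, unique up to a constant.

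If $f_Y$ is not constant on $G'$, let $w_Y$ be the partition of $G'$ into its two level sets. We have $uw_Y=w_{uY}$ for $u\in L'$. The edges of $\partial w_Y$ have their endpoints in $Y\cap G'$, and $\pi$ sends them into $\partial\ov w$. By Proposition~\ref{prop:stabilisers}, $w_Y$ is a wall whose stabiliser contains $H_Y$ with finite index, and these walls fall into finitely many $L'$-orbits. For $g,h\in G'$, summing along a path gives
\[f(g)-f(h)=\sum_Y\bigl(f_Y(g)-f_Y(h)\bigr),\]
with finitely many nonzero terms. So if $\ov w$ separates $\pi(g)$ from $\pi(h)$, then some $w_Y$ separates $g$ from $h$.

Carry out this construction for one wall in each orbit of $\ov\calW$, and let $\calW$ consist of the $G'$-translates of the resulting walls. For every $\ov w\in\ov\calW$ that separates $\pi(g)$ from $\pi(h)$, there is then $w\in\calW$ that separates $g$ from $h$ and satisfies $\pi(\partial w)\subset\partial\ov w$. Let $M$ bound the number of walls of $\ov\calW$ whose coboundary contains a given edge. As $\partial w$ is nonempty, each $w$ arises from at most $M$ walls $\ov w$. This proves the inequality.
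\end{proof}

Combining Propositions~\ref{prop:sageev} and~\ref{prop:liftwalls}, we obtain:

\begin{theorem}\label{thm:liftaction}
Assume that $G'$ is hyperbolic and that $\ov G$ acts cocompactly on a CAT(0) cube complex $\ov C$ with quasiconvex hyperplane stabilisers. Then $G'$ acts cocompactly on a CAT(0) cube complex $C$ with quasiconvex hyperplane stabilisers, in such a way that $\pi(V)$ has bounded orbits in $\ov C$ whenever $V\leq G'$ has bounded orbits in $C$. \qed
\end{theorem}

\begin{remark}
The action on $\ov C$ is not required to be proper. In particular, if a hyperbolic group has no unbounded cocompact action on a CAT(0) cube complex with quasiconvex hyperplane stabilisers, then none of its sufficiently long peripherally finite fillings has one.
\end{remark}

\section{Cubulating the unfilled group}\label{sec:proof}

We first remove the assumption that the given filling is peripherally finite.

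\begin{lemma}\label{lem:finite}
If $G(\bfN)$ is cubulable and avoids $\Phi$, then there is $\bfN''\geq\bfN$ such that $G(\bfN'')$ is cubulable, peripherally finite, and avoids $\Phi$.
\end{lemma}

\begin{proof}
The group $G(\bfN)$ is both hyperbolic and hyperbolic relative to the groups $P_i/N_i$. These therefore form an almost malnormal collection of quasiconvex subgroups, and they are residually finite. The elements of $\Phi\cap P_i$ are nontrivial in $P_i/N_i$. Choose a finite index normal subgroup of $P_i/N_i$ that misses their images and lies in the subgroup given by Theorem~\ref{thm:MSQT}. Let $N_i''$ be its preimage in $P_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
By Lemma~\ref{lem:finite}, we may assume that $\bfN$ is peripherally finite. The group $G'=G(\bfN')$ is hyperbolic, since its peripheral subgroups are.

Let $\ov G$ act properly and cocompactly on a CAT(0) cube complex $\ov C$. The hyperplane stabilisers act cocompactly on convex subspaces, so they are quasiconvex. Let $C$ be the complex given by Theorem~\ref{thm:liftaction}, and let $V\leq G'$ be the stabiliser of a cell of $C$. By Theorem~\ref{thm:GM}, the subgroup $V$ is quasiconvex, and it suffices to show that it is cubulable.

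The group $\pi(V)$ has bounded orbits in $\ov C$, so it is finite. Thus $V_0=V\cap K$ has finite index in $V$. In particular, it is finitely generated and quasiconvex. By Lemma~\ref{lem:kernel} and the Kurosh subgroup theorem,
\[V_0=F*V_1*\dots*V_l,\]
where $F$ is free of finite rank and each $V_j$ is conjugate into some $P_i/N_i'$. As a free factor of $V_0$, the group $V_j$ is undistorted in $G'$. It is then undistorted in the conjugate of $P_i/N_i'$ that contains it, and so it is cubulable. It follows that $V_0$ is cubulable, and hence so is $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G$ is cubulable, then the members of $\scrP$ are cubulable and residually finite, and Theorem~\ref{thm:MSQT} gives (2). Clearly (2) implies (3). To see that (3) implies (1), apply Theorem~\ref{thm:monotone} with every $N_i'$ trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rf}]
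By Lemma~\ref{lem:finite}, we may assume that the given filling $\bfN$ is peripherally finite. Let $1\neq g\in G$. Since the $P_i$ are residually finite, there are peripherally finite fillings $\bfN'\leq\bfN$ that avoid any given finite set. By Theorem~\ref{thm:filling}(1), the element $g$ survives in one of them. That filling is cubulable by Theorem~\ref{thm:monotone}, so it is residually finite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:powers}]
Let $\scrP$ consist of the maximal cyclic subgroup containing $g$, and choose $n_0$ so that $\langle g^n\rangle$ misses $\Phi$ for all $n\geq n_0$. One implication is given by Theorem~\ref{thm:main}. The other is Theorem~\ref{thm:MSQT}, applied to suitable multiples $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:amalgam}]
Since $U$ is hyperbolic relative to $C$, the amalgam $\Gamma$ is hyperbolic relative to $V$ \cite[Theorem 0.1]{Dahmani}. So $\Gamma$ is hyperbolic, and $V$ is almost malnormal and quasiconvex in it. Let $\Phi$ be given by Theorem~\ref{thm:main} for $(\Gamma,\{V\})$, and let $\dot C$ be given by Theorem~\ref{thm:MSQT} for $(U,\{C\})$.

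By the hypothesis on $C$ and the residual finiteness of $V$, there is a finite index subgroup $N\lhd V$ that misses $\Phi$ and satisfies $N\cap C\leq\dot C$. We may also require that $C/(N\cap C)$ embeds in $\ov U=U/\ncl{N\cap C}$, by Theorem~\ref{thm:filling}(1). Then
\[\Gamma/\ncl{N}=\ov U*_{C/(N\cap C)}(V/N)\]
is an amalgam of a cubulable group and a finite group. It is cubulable, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Ascending HNN extensions of hyperbolic groups}\label{sec:ascending}

The goal of this section is to prove Theorem~\ref{thm:ascending}. Let
\[\Gamma=\langle H,t\mid tht^{-1}=\alpha(h)\rangle\]
be as in its statement. We will fill the part of $H$ on which $\alpha$ is invertible, and so reduce to the second of the following two results.

\begin{theorem}[\cite{DKM}]\label{thm:DKM}
If $A$ and $A\rtimes\bbZ$ are hyperbolic, then $A\rtimes\bbZ$ is cubulable.
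\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{OpenAI}}]\label{thm:free}
A hyperbolic ascending HNN extension of a finitely generated free group is cubulable.
\end{theorem}

\subsection{A fixed free factor system}

By a \emph{free factor system} we mean the set of all conjugates of nontrivial subgroups $A_1,\dots,A_l$, where $A_1*\dots*A_l$ is a free factor of $H$. Its members are self-normalising, and distinct members intersect trivially. We write $\calA\preceq\calB$ if each member of $\calA$ lies in a member of $\calB$. Chains in this order have bounded length, since $\sum_j(2\operatorname{rank}A_j-1)$ is strictly monotone.

By the Kurosh subgroup theorem, the nontrivial intersections of the members of two systems form a system. So do the nontrivial preimages under $\alpha$ of the members of a system $\calA$, and we denote this system by $\alpha^{-1}\calA$. We say that $\calA$ is \emph{fixed} if $\alpha$ maps each member onto a member and permutes their conjugacy classes.

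Let $H=H_1*\dots*H_r*F$ be a Grushko decomposition, with each $H_j$ one-ended and $F$ free. Each $\alpha(H_j)$ is conjugate into one of the one-ended factors. Suppose that a positive power of $\alpha$ sends $H_j$ into a conjugate of itself. It then sends $H_j$ onto that conjugate, because one-ended torsion-free hyperbolic groups are co-Hopfian \cite{Sela}. We obtain a subgroup $H_j\rtimes\bbZ$ of $\Gamma$, which contains no $\bbZ^2$, so $H_j$ is a closed surface group \cite[Proposition 4.1]{DKM}. These periodic factors form a fixed system $\calA_0$, possibly empty.

Every other $H_j$ embeds in a periodic one, so it is also a closed surface group. In particular, $H$ is residually finite and all its finitely generated subgroups are quasiconvex.

Choose a maximal fixed system $\calA\succeq\calA_0$. The chain $\calA\preceq\alpha^{-1}\calA\preceq\alpha^{-2}\calA\preceq\cdots$ stabilises at a system
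\[\calS=\alpha^{-m}\calA=\alpha^{-1}\calS.\]
The map $\alpha^m$ sends each member of $\calS$ into a member of $\calA$. Since $\alpha$ is injective and $\calA$ is fixed, we have $\calA\subset\calS$. Thus $\alpha$ induces a self-map of the set of conjugacy classes in $\calS$, whose periodic points are the classes in $\calA$. Each $H_j$ lies in a member of $\calS$. So $H$ acts cocompactly on a tree $T$ with trivial edge stabilisers, whose nontrivial vertex stabilisers are the members of $\calS$.

For free groups, the systems $\calA$ and $\calS$ were introduced by Mutanguha \cite{Mutanguha}. The next lemma says that there are no twinned subgroups in the sense of \cite{DK}, and its proof adapts an argument of Takahasi \cite{Takahasi}. We write $\ad_h$ for conjugation by $h$.

\begin{lemma}\label{lem:twins}
If $h\in H$ and $n\geq1$, then $\ad_h\circ\alpha^n$ preserves at most one member of $\calA$.
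\end{lemma}

\begin{proof}
Suppose that it preserves distinct members $A$ and $A'$. Let $\calY$ consist of the members of $\calA$ and the conjugates of the groups $\alpha^j(\langle A,A'\rangle)$, for $j\geq0$. This family has finitely many conjugacy classes, and $\alpha$ permutes them. Choose $q\geq1$ such that $\alpha^q$ fixes each of them.

Let $\calB$ be the smallest free factor system such that each member of $\calY$ lies in a member of $\calB$. The system $\alpha^{-1}\calB$ has the same property, so $\alpha$ maps members of $\calB$ into members of $\calB$. We will show that $\calB$ is fixed. This contradicts the maximality of $\calA$, because $\langle A,A'\rangle$ lies in no member of $\calA$.

Let $B\in\calB$, and let $\calY_B$ be the set of members of $\calY$ that lie in $B$. By minimality of $\calB$, this set is nonempty, and $B$ has no nontrivial free splitting in which all members of $\calY_B$ are elliptic. Choose $\gamma=\ad_g\circ\alpha^q$ that preserves one member of $\calY_B$. Then $\gamma(B)\leq B$, and $\gamma$ fixes each of the finitely many $B$-conjugacy classes in $\calY_B$. It suffices to show that $\gamma(B)=B$. If $B$ is elliptic in $T$, then $B\in\calA$ and we are done, so assume that it is not.

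Put $B_j=\gamma^j(B)$, let $T_j\subset T$ be its minimal subtree, and consider the maps of finite graphs
\[\theta_j:B_{j+1}\backslash T_{j+1}\longrightarrow B_j\backslash T_j.\]
Every $B_j$-orbit of edges of $T_j$ meets the minimal subtree of a non-elliptic group $\gamma^j(Y)$ with $Y\in\calY_B$. Otherwise, collapsing the other orbits would give a free splitting of $B_j$ in which all the $\gamma^j(Y)$ are elliptic. Since $\gamma^j(Y)$ is conjugate to $Y$, the number of edges of $B_j\backslash T_j$ is bounded independently of $j$. Since $\gamma^{j+1}(Y)$ is conjugate to $\gamma^j(Y)$ in $B_j$, the map $\theta_j$ is surjective. Hence $\theta_j$ is an isomorphism of graphs for all large $j$. Fix such a $j$.

As $\alpha^{-1}\calS=\calS$, the nontrivial vertex stabilisers of $B_j$ are the groups $\gamma^j(B\cap S)$, where $S\in\calS$ and $B\cap S\neq1$. On the vertices with nontrivial stabiliser, $\theta_j$ is therefore the self-map that $\gamma$ induces on the finite set of $B$-conjugacy classes of these groups $B\cap S$. This self-map is injective, so it is a permutation. Each such $S$ is thus periodic, and belongs to $\calA$. It follows that $S\leq B$ and that $\gamma(S)\in\calA$. Consequently, every vertex of $T_{j+1}$ has the same stabiliser in $B_{j+1}$ as in $B_j$.

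We have shown that the inclusion $B_{j+1}\leq B_j$ is induced by an isomorphism of graphs of groups. So $B_{j+1}=B_j$, and $\gamma(B)=B$ by injectivity.
\end{proof}

\subsection{The peripheral structure}

Let $\widehat H=\bigcup_{j\geq0}t^{-j}Ht^j$ be the kernel of the natural map $\Gamma\to\bbZ$, and let $\widehat\calA$ be the set of $\Gamma$-conjugates of the members of $\calA$. Conjugation by a large power of $t$ sends any finitely many members of $\widehat\calA$ into $\calA$, and any finitely many elements of $\widehat H$ into $H$. So the members of $\widehat\calA$ are self-normalising in $\widehat H$, and distinct members intersect trivially. As $\calA$ is fixed, the normaliser $Q_A$ in $\Gamma$ of $A\in\widehat\calA$ has the form $A\rtimes\bbZ$. Let $\scrP$ consist of the groups $Q_A$, with one $A$ from each of the finitely many $\Gamma$-orbits.

\begin{lemma}\label{lem:malnormal}
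The collection $\scrP$ is malnormal.
\end{lemma}

\begin{proof}
Let $A\neq A'$ be in $\widehat\calA$, and let $g\in Q_A\cap Q_{A'}$. If $g\in\widehat H$, then $g\in A\cap A'=1$. Otherwise, after conjugating by a power of $t$ and possibly inverting $g$, we have $A,A'\in\calA$ and $g=ht^n$ with $h\in H$ and $n\geq1$. This contradicts Lemma~\ref{lem:twins}.
\end{proof}

For quasiconvexity, we use a retraction of the kind constructed by Mitra \cite{Mitra}; compare \cite{DKM} for automorphisms.

\begin{lemma}\label{lem:quasiconvex}
Each $Q_A$ is quasiconvex in $\Gamma$.
\end{lemma}

\begin{proof}
We may take $A\in\calA$. After passing to a finite index subgroup $\langle H,t^n\rangle$ and changing the stable letter, we may assume that $\alpha(A)=A$. It is enough to treat $Q=\langle A,t\rangle$.

The Bass--Serre tree $\calT$ of $\Gamma$ has vertex set $\Gamma/H$, and $Q$ preserves the line through the vertices $t^nH$. Up to translation by a power of $t$, a vertex at distance $j\geq1$ from this line has the form $h_1th_2t\cdots h_jtH$, with $h_1,\dots,h_j\in H$ and $h_1\notin\alpha(H)$.

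Suppose that such a vertex is fixed by $1\neq a\in A$, and that $j>m$. Then $a=h_1\alpha(y)h_1^{-1}$, where $y$ is conjugate in $H$ to $\alpha^{j-1}(z)$ for some $z\in H$. The element $z$ lies in a member of $\alpha^{-j}\calA=\calS$, so $y$ lies in a member $A_1$ of $\calA$. Then $h_1\alpha(A_1)h_1^{-1}=A$. Since $\alpha$ permutes the conjugacy classes in $\calA$, we have $A_1=uAu^{-1}$ for some $u\in H$. Thus $h_1\alpha(u)$ normalises $A$, so it lies in $A\leq\alpha(H)$. This contradicts $h_1\notin\alpha(H)$.

Let $\calT'$ be the subtree of vertices fixed by some nontrivial element of $A$. We have just seen that it lies within $m$ of the line. For each $j$, there are finitely many double cosets $Ah\alpha^j(H)$ in $H$ with $A\cap h\alpha^j(H)h^{-1}\neq1$, because both subgroups are quasiconvex \cite{GMRS}. So $Q$ acts cocompactly on $\calT'$. For a vertex $v$ of $\calT'$, the stabiliser $Q_v=A\cap\Gamma_v$ is finitely generated, hence quasiconvex in $\Gamma_v\cong H$. For an edge $e$ that leaves $\calT'$, the stabiliser $Q_e$ is trivial.

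Consider the tree of hyperbolic spaces on which $\Gamma$ acts geometrically. Its edge spaces are quasiisometrically embedded in its vertex spaces. Choose, $Q$-equivariantly, an orbit of $Q_v$ in the space over each vertex $v$ of $\calT'$, and let $\rho_v$ be the nearest point projection onto this orbit within that vertex space.

If $e=[v,w]$ is an edge of $\calT'$, then on the space over $e$, both $\rho_v$ and $\rho_w$ are uniformly close to the projection onto an orbit of $Q_e=Q_v\cap\Gamma_e=Q_w\cap\Gamma_e$. If $e$ leaves $\calT'$ at $v$, then $\rho_v$ sends the space over $e$ to a set of uniformly bounded diameter, and we send everything beyond $e$ to a point of this set. Together, these maps form a coarsely Lipschitz retraction of $\Gamma$ to $Q$ with its own word metric. Hence $Q$ is undistorted.
\end{proof}

\subsection{The filling}

\begin{lemma}\label{lem:virtuallyfree}
Let $\beta$ be any endomorphism of a finitely generated virtually free group $E$. Then $\langle E,t\mid tet^{-1}=\beta(e)\rangle$ has a finite index subgroup that is an ascending HNN extension of a finitely generated free group.
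\end{lemma}

\begin{proof}
Choose a free finite index subgroup $E_1\lhd E$ that is mapped into itself by every endomorphism. The ranks of the free groups $\beta^j(E_1)$ and the indices $[\beta^j(E):\beta^j(E_1)]$ are nonincreasing, hence eventually constant. Since free groups of finite rank are Hopfian, $\beta$ is injective on $\beta^j(E)$ for large $j$. Replacing $E$ by $\beta^j(E)$ does not change the group defined by the presentation, so we may assume that $\beta$ is injective.

The normal subgroups $\beta^{-j}(E_1)$ are then torsion-free and form an increasing chain. This chain stabilises at a free finite index subgroup $E_0$ with $\beta^{-1}(E_0)=E_0$. So $\beta$ induces an automorphism of $E/E_0$, and $\langle E_0,t\rangle$ is the preimage of $\bbZ$ under the resulting map to $(E/E_0)\rtimes\bbZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ascending}]
By Lemmas~\ref{lem:malnormal} and~\ref{lem:quasiconvex}, the collection $\scrP$ is malnormal and quasiconvex. Its members are cubulable by Theorem~\ref{thm:DKM}. Let $\Phi$ be given by Theorem~\ref{thm:main}, and enlarge it so that Theorem~\ref{thm:filling} holds for the fillings that avoid it.

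For each $Q_A\in\scrP$, choose a characteristic finite index subgroup $\dot A\leq A$ that misses $\Phi$. It is normal in $Q_A$, with virtually cyclic quotient. The corresponding filling $\ov\Gamma$ is therefore hyperbolic. By conjugation, we obtain a subgroup $\dot A$ for every $A\in\widehat\calA$.

Each $S\in\calS$ lies in a unique $A\in\widehat\calA$, and we put $\dot S=S\cap\dot A$. Let $\ov H$ be the quotient of $H$ by all the subgroups $\dot S$. It is a free product of finitely many finite groups and a free group of finite rank. The endomorphism $\alpha$ maps each $\dot S$ into another such subgroup, so it induces an endomorphism $\ov\alpha$ of $\ov H$. Since $\calA\subset\calS$, the groups $\dot S$ and the groups $\dot A$ have the same normal closure in $\Gamma$. Thus
\[\ov\Gamma=\langle\ov H,t\mid tht^{-1}=\ov\alpha(h)\rangle.\]
By Lemma~\ref{lem:virtuallyfree} and Theorem~\ref{thm:free}, the group $\ov\Gamma$ is cubulable. Theorem~\ref{thm:main} now shows that $\Gamma$ is cubulable.
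\end{proof}

\end{document}
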